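\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mr}{\mathcal{R}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sine}{\mathrm{Sine}}
\newcommand{\head}[1]{\vskip.1in{\it #1}}

\begin{document}
\title{Bulk universality for submatrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random submatrix, universality, sine process, Hadamard matrix, circular ensemble}
\subjclass[2020]{60B20, 15B52}
\begin{abstract}
Let $M$ be a deterministic Hermitian matrix of order $n$ whose resolvent is flat and has no hidden symmetry, and let $k$ be proportional to $n$. We prove that near any point of the bulk, and on the scale of their spacing, the eigenvalues of a random principal submatrix of order $k$ converge to the sine process of the Gaussian orthogonal or unitary ensemble. In particular, almost all such submatrices of a symmetric Hadamard matrix have the Gaudin--Mehta spacing distribution. The theorem also covers the singular values of random submatrices of the discrete Fourier matrix. The proof uses Gaussian elimination in random order, a two-replica argument, and the uniqueness of Haar measure.
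\end{abstract}
\maketitle

For a matrix $M$ and sets of indices $I,J$, write $M_{IJ}$ for the submatrix with rows in $I$ and columns in $J$. Throughout, $M$ is a deterministic Hermitian matrix of order $n$, the set $I$ is uniformly distributed among the $k$-element subsets of $\{1,\dots,n\}$, and $\lambda_1\le\dots\le\lambda_k$ are the eigenvalues of $A=M_{II}$. Chatterjee and Ledoux \cite{CL} proved that for large $k$ the empirical distribution of the $\lambda_i$ hardly depends on $I$. Here we look at the same spectrum on the scale of individual eigenvalues.

The \emph{circular ensemble} of order $r$ is the law of $WW^\top$ if $\beta=1$, and of $W$ if $\beta=2$, where $W$ is a Haar unitary matrix. Its eigenangles in $(-\pi,\pi]$, multiplied by $r/2\pi$, converge as $r\to\infty$ to a stationary ergodic point process of intensity one. This process, $\sine_\beta$, is also the bulk limit of the Gaussian orthogonal ($\beta=1$) or unitary ($\beta=2$) ensemble. The law of its typical gap is the Gaudin--Mehta distribution \cite{Mehta}. The first theorem says that the choice of $I$ is by itself enough randomness to produce these statistics.

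\begin{thm}\label{had}
Suppose that $\sqrt n\,M$ is a symmetric Hadamard matrix, or that $\sqrt{n-1}\,M$ is a symmetric conference matrix. Let $n\to\infty$ with $k/n\to p\in(0,1)$, and put
\[
\rho(E)=\frac{\sqrt{4p(1-p)-E^2}}{2\pi p\,(1-E^2)},\qquad |E|<2\sqrt{p(1-p)} .
\]
For every $E$ in this range, the point process $\{k\rho(E)(\lambda_i-E)\}$ converges in law to $\sine_1$. Moreover, for every interval $[a,b]$ in this range, $a<b$, the empirical distribution of the gaps $k\rho(\lambda_i)(\lambda_{i+1}-\lambda_i)$ with $\lambda_i\in[a,b]$ converges in probability to the Gaudin--Mehta distribution with $\beta=1$.
\end{thm}

This comes from a result in which the spectrum of $M$ is arbitrary. From now on $p=k/n$, and $g(\omega)=n^{-1}\tr(M-\omega)^{-1}$. Suppose that $E\in\rr$ and $\omega$ in the upper half plane satisfy
\begin{equation}\label{sub}
g(\omega)=\frac{1-p}{E-\omega},
\end{equation}
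and define
\[
\rho=\frac{\im g(\omega)}{\pi p},\qquad
B=\sqrt{\frac{1-p}{p}}\,\biggl(\frac{(M-\omega)^{-1}}{g(\omega)}-1\biggr).
\]
Let $\circ$ denote the entrywise product, $\|\cdot\|$ the operator norm, and $\Pi$ the orthogonal projection onto the constant vectors.

\begin{thm}\label{main}
Let $M,k,E,\omega$ depend on $n$ and satisfy \eqref{sub}. Assume that for a constant $c>0$ we have $c\le p\le 1-c$, $\im\omega\ge c|E-\omega|$, and
\begin{itemize}
\item[(A)] $\max_{i,j}|B_{ij}|\le n^{-1/2+o(1)}$;
\item[(B)] $\|(1-K)^{-1}\|\le 1/c$ for $K=B\circ\bar B-\Pi$, $K=B\circ B$ and $K=B\circ B^\top$;
\item[(C)] either $M$ is real, and then $\beta=1$; or the bound in {\rm (B)} also holds for $K=B\circ B^*$, and then $\beta=2$.
\end{itemize}
Then the point process $\{k\rho(\lambda_i-E)\}$ converges in law to $\sine_\beta$.
\end{thm}

\noindent{\it Remarks.} (i) There is no averaging over $E$ or $k$. The hypotheses concern the resolvent of $M$ at a single point $\omega$ away from the real axis. Equation \eqref{sub} is the subordination equation for free compression, and the lower bound on $\im\omega$ places $E$ in the bulk.

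(ii) Unlike the theorem of \cite{CL}, this one cannot hold for all $M$. Condition (A) excludes diagonal matrices. The first part of (B) excludes block diagonal matrices, whose spectra are superpositions. The rest of (B) and (C) exclude symmetries that change the limit, such as $E$ being a center of symmetry of the spectrum, or a complex $M$ being diagonally conjugate to a real one. We do not expect the exponent in (A) to be optimal, and the proof gives no rate of convergence.

(iii) For matrices of this kind the global distribution of the $\lambda_i$ was identified by Farrell \cite{F}, Anderson and Farrell \cite{AF}, Magsino, Mixon and Parshall \cite{MMP} and Kunisky \cite{Ku}. Haikin, Zamir and Gavish \cite{HZG} gave numerical evidence that random subsets of many deterministic frames behave like Jacobi ensembles. A spectral gap for the matrix of squared moduli, as in (B), is the criterion for random matrix statistics on quantum graphs conjectured by Tanner \cite{Ta}; see also \cite{GA}.

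(iv) The closest local theorems that we know assume Haar distributed eigenvectors: Metcalfe \cite{Me} treats corners of unitarily invariant matrices, and Che and Landon \cite{ChL} treat sums. Those models, like Wigner matrices \cite{ESY,TV}, have on the order of $n^2$ random parameters. Here there are at most $n$ random bits, and changing one of them moves the eigenvalues by an amount comparable to their spacing, so the usual comparison arguments do not apply. To our knowledge, bulk universality was not known for the random submatrices of any explicit sequence of matrices.

(v) Several ideas are borrowed. The centering below is the coherent potential approximation \cite{So}, and the elimination is a discrete relative of the random characteristics of \cite{SW}. Scattering matrices, circular ensembles and Cauchy ensembles are linked in \cite{Br}. For $\beta=2$, Borodin and Olshanski \cite{BO} recover the sine process from the corners of an infinite Cauchy matrix, and large eigenvalues are recovered from random submatrices in \cite{KG}. The central step, Lemma \ref{gauss}, is in the spirit of the theorem of Diaconis and Freedman \cite{DF} on typical projections. A Gaussian law for eigenvectors of random regular graphs was proved by other means in \cite{BS}.

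\head{Three illustrations.} If $M^2=1$ and $\alpha=n^{-1}\tr M$, then $(M-\omega)^{-1}=(M+\omega)/(1-\omega^2)$, and \eqref{sub} reads $p\omega^2-(E-\alpha)\omega+1-p-\alpha E=0$. When the roots are not real,
\[
\rho=\frac{\sqrt{4p(1-p-\alpha E)-(E-\alpha)^2}}{2\pi p\,(1-E^2)},\qquad
B=e^{-i\varphi}\frac{M-\alpha}{\sqrt{1-\alpha^2}},\quad \varphi=\arg(\alpha+\omega).
\]
Keep $\alpha$ away from $\pm1$ and the roots away from the real axis.

First let $M$ be real, with diagonal entries $\alpha+O(n^{-1/2})$ and off-diagonal entries of equal modulus. Up to errors of norm $O(1/n)$, we have $B\circ\bar B=\Pi$ and $B\circ B=e^{-2i\varphi}\Pi$. So Theorem \ref{main} applies with $\beta=1$. This covers the matrices of Theorem \ref{had} and, after an affine change, the Gram matrices of real equiangular tight frames with redundancy bounded away from $1$ and $\infty$.

Next let $M=\bigl(\begin{smallmatrix}0&F\\F^*&0\end{smallmatrix}\bigr)$, where $F$ is the unitary discrete Fourier matrix. The positive $\lambda_i$ are the nonzero singular values of a random submatrix of $F$ with $k$ rows and columns in all. Now $B\circ\bar B$ is symmetric with nonzero eigenvalues $\pm1$, both simple, $B\circ B^\top=e^{-2i\varphi}B\circ\bar B$, and the other two products have norm $O(n^{-1/2})$. So Theorem \ref{main} applies with $\beta=2$ when $E$ stays away from $0$. If $F$ is any normalized real Hadamard matrix, it applies with $\beta=1$.

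Finally, take any $n$ numbers in $[-1,1]$, let $M$ be a circulant matrix with these eigenvalues, and suppose $\im\omega\ge c$. The eigenvalues $b_j$ of $B$ are bounded, with mean $0$ and mean square modulus $1$. The eigenvalues of the four entrywise products are cyclic correlations of $(b_j)$ and $(\bar b_j)$. By concentration on the symmetric group, for almost all orderings (A) holds and all these correlations are $o(1)$, except $n^{-1}\sum|b_j|^2$ and $n^{-1}\sum b_j^2$. The former is removed by $\Pi$. The latter stays away from $1$, because $|\im b_j|$ is comparable to $|b_j-\sqrt{p/(1-p)}|$. So every bounded spectrum occurs.

\head{Martingales and circular ensembles.} We use one concentration inequality, in the following weakened form.

\begin{thm}[Tropp \cite{Tr}, Corollary 1.3]\label{freed}
Let $Y_j$ be martingale differences with values in matrices with at most $L$ rows and columns. If $\|Y_j\|\le u$ and $\sum_j\ee(\|Y_j\|^2\mid\mathrm{past})\le u^2$, then the probability that some partial sum has norm at least $ru$ is at most $2Le^{-r^2/(2+r)}$.
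\end{thm}

We take $r=\log^2L$. The bound is then $O(L^{-\infty})$, meaning $O(L^{-d})$ for every $d$. Applied to a Doob martingale, the theorem shows that the sum over a uniform subset of given size of $L$ fixed matrices of norm at most $u$ is within $2u\sqrt L\log^2L$ of its mean, with the same exceptional probability.

Let $\ff=\rr$ if $\beta=1$ and $\ff=\cc$ if $\beta=2$. A matrix $V$ with $1-V$ invertible is unitary exactly when $2(1-V)^{-1}=1+iH$ with $H$ Hermitian. We then write $V=V(H)$. An eigenvalue $e^{i\varphi}$ of $V$ corresponds to the eigenvalue $\cot(\varphi/2)$ of $H$. If $V(H)$ has the circular distribution of order $\ell$, then $H$ has density proportional to $\det(1+H^2)^{-1-\beta(\ell-1)/2}$ on the Hermitian matrices over $\ff$ (see \cite{Br}). This is the \emph{Cauchy ensemble}.

Let $SU(\ell)$ act on unitary matrices by $V\mapsto WV$ if $\beta=2$, and on symmetric unitary matrices by $V\mapsto WVW^\top$ if $\beta=1$. The orbits are the sets $\{\det V=u\}$. Let $\nu_{\ell,u}$ be the invariant probability measure on such an orbit. For $\ell\ge2$, almost every $V$ is of the form $V(H)$, since $\det(1-V)$ is a nonzero real analytic function on the orbit.

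\begin{lem}\label{det}
Fix $r$, and let $V(H)$ have law $\nu_{\ell,u}$. As $\ell\to\infty$, the upper left $r\times r$ corner of $H$ converges in total variation to the Cauchy ensemble, uniformly in $u$.
\end{lem}

\begin{proof}
We follow a computation of Hua (see \cite{BO}). Let $H$ be Cauchy of order $j+1$, with corner $H'$ of order $j$ and last column $(v,h)$. Then $\det(1+iH)=z\det(1+iH')$, where
\[
z=1+ih+v^*(1+iH')^{-1}v=1+|w|^2+iy,\qquad w=(1+H'^2)^{-1/2}v .
\]
The substitution of $(w,y)$ for $(v,h)$ has Jacobian $\det(1+H'^2)^{\beta/2}$. It shows that $H'$ is Cauchy and independent of $\varphi_j=\arg z$, which has density proportional to $\cos^{\beta j}\varphi$ on $(-\pi/2,\pi/2)$.

So if $H$ is Cauchy of order $\ell$ with corner $H_r$, then
\[
\det V(H)=(-1)^{\ell-r}e^{-2i(\varphi_r+\dots+\varphi_{\ell-1})}\det V(H_r),
\]
with $H_r$ and the $\varphi_j$ independent. For an integer $q\ne0$ and large $j$ we have $|\ee e^{2iq\varphi_j}|\le1-c_q/j$. Also $\sum_q|\ee e^{2iq\varphi_r}\,\ee e^{2iq\varphi_{r+1}}|<\infty$ by Parseval's identity. Hence the density $f_\ell$ of the unimodular prefactor is continuous and tends uniformly to $1$. Given $\det V(H)=u$, the corner has density $f_\ell(u/\det V(H_r))$ relative to the Cauchy ensemble. This identifies its law under $\nu_{\ell,u}$ for almost all $u$, and by weak continuity for all $u$.
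\end{proof}

\head{A unitary reformulation.} Assume from now on the hypotheses of Theorem \ref{main}, with $n$ large. Constants may depend on $c$ and on parameters that have been fixed, but not on $n$. The map $\omega\mapsto\omega+(1-p)/g(\omega)$ is open. So after an arbitrarily small change of $E$ and $\omega$, we may assume that $E$ is not an eigenvalue of any principal submatrix. Put
\[
U=(M-\bar\omega)(M-\omega)^{-1},\qquad \theta_+=\frac{E-\bar\omega}{E-\omega},\qquad\theta_-=1,
\]
\[
s=p+(1-p)\theta_+,\quad \kappa=\sqrt{p(1-p)}\,(\theta_+-1),\quad
\tau_+=\sqrt{\tfrac{1-p}{p}},\quad\tau_-=-\sqrt{\tfrac{p}{1-p}} .
\]
Then $U$ is unitary, and \eqref{sub} gives
\[
U=s+\kappa B,\qquad \theta_\pm=s+\kappa/\tau_\pm,\qquad |\kappa|^2=1-|s|^2 .
\]
By hypothesis $|\kappa|$ is bounded below. Say that $i$ has \emph{type} $+$ if $i\in I$ and type $-$ otherwise, and define $\theta_i,\tau_i$ accordingly. Note that $\ee\tau_i=0$ and $\ee\tau_i^2=1$. Let $\Theta=\operatorname{diag}(\theta_i)$. For diagonal matrices we abbreviate $\Theta_{TT}$ to $\Theta_T$.

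Row $i$ of $(\Theta-U)(M-\omega)$ is row $i$ of $(\theta_+-1)(M-E)$ if $i\in I$, and row $i$ of the scalar matrix $\bar\omega-\omega$ otherwise. Therefore $G=(\Theta-U)^{-1}$ exists, and
\begin{equation}\label{GII}
G_{II}=(\theta_+-1)^{-1}\bigl(1+(E-\omega)(A-E)^{-1}\bigr).
\end{equation}
Since $\bar\Theta U$ is unitary, $2G\Theta=1+iN$ with $N$ Hermitian. The same is true of its principal submatrices. So for every set $T$ there is a unitary matrix $S(T)=s+\kappa B(T)$ such that
\[
G_{TT}=(\Theta_T-S(T))^{-1}.
\]
Thus $\Theta_T-S(T)$ is a Schur complement of $\Theta-U$, and $\|B(T)\|\le C$. If $\beta=1$, then $S(T)$ is symmetric. Let $X(T)=G_{\cdot T}G_{TT}^{-1}$. The vector $\psi=X(T)w$ is the unique solution of
\begin{equation}\label{state}
\psi_T=w,\qquad ((\Theta-U)\psi)_i=0\quad\text{for } i\notin T,
\end{equation}
and it satisfies $((\Theta-U)\psi)_T=(\Theta_T-S(T))w$. Both $S(T)$ and $X(T)$ are determined by the types outside $T$.

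Let $\phi(z)=(z-s)/(1-\bar sz)$. Choose square roots $w_\pm$ of $\phi(\theta_\pm)$, and let $\Omega$ be the corresponding diagonal square root of $\phi(\Theta)$. Define
\[
D=\frac{\Omega^{-1}(\Theta-s)}{|\kappa|},\qquad
\Gamma=\frac{2\bar s(\Theta-s)}{|\kappa|^2},\qquad 1+iH=2DGD+\Gamma .
\]
Let $x_i(T)$ be row $i$ of $DX(T)$, and $x_J(T)$ the matrix of these rows for $i\in J$. For a square matrix $\me$, write $\me=\re\me+i\im\me$ with both parts Hermitian.

\begin{lem}\label{alg}
{\rm (a)} $H$ is Hermitian, and $V(H_{JJ})=\Omega_J^{-1}\phi(S(J))\Omega_J^{-1}$ for every $J$.

{\rm (b)} $H_{II}=h_0-(\pi\rho)^{-1}(A-E)^{-1}$, where $h_0$ is a bounded scalar.

{\rm (c)} Let $J$ and $T$ be disjoint, and put
\[
\me=2D_J\bigl[(\Theta_J-S(T\cup J)_{JJ})^{-1}-(\Theta_J-s)^{-1}\bigr]D_J .
\]
Then, with $x_J=x_J(T)$,
\begin{equation}\label{two}
x_Jx_J^*=1+\re\me,\qquad H_{JJ}=x_JN_{TT}x_J^*+\im\me .
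\end{equation}
If $b=B(T\cup J)_{JJ}$ has small norm, then $\me=2\bar\kappa^{-1}\Omega_J^{-1}b\,\Omega_J^{-1}+O(\|b\|^2)$.
\end{lem}

\begin{proof}
Invert the identity
\[
\phi(\Theta_J)-\phi(S)=|\kappa|^2(1-\bar s\Theta_J)^{-1}(\Theta_J-S)(1-\bar sS)^{-1}
\]
with $S=S(J)$, and write $1-\bar sS=(1-\bar s\Theta_J)+\bar s(\Theta_J-S)$. This gives $2\Omega_J(\Omega_J^2-\phi(S))^{-1}\Omega_J=2D_JG_{JJ}D_J+\Gamma_J$, which is (a). One checks that $\Theta\bar D=D$, so $D_{ii}^2=\theta_+p/(1-p)$ for $i\in I$. Now (b) follows from \eqref{GII} and \eqref{sub}.

For (c), let $X=X(T)_{J\cdot}$, so that $iN_{JT}=X(1+iN_{TT})$. Taking a Schur complement in the submatrix of $2G\Theta$ on $T\cup J$ gives
\[
2(\Theta_J-S(T\cup J)_{JJ})^{-1}\Theta_J=1+iN_{JJ}-X\,iN_{TJ}=1+iN_{JJ}+X(1-iN_{TT})X^* .
\]
Multiply by $D_J$ on the left and $\bar D_J$ on the right, and add $\Gamma_J$. Since $2D^2(\Theta-s)^{-1}+\Gamma=2$, we get $2+\me=1+iH_{JJ}+x_J(1-iN_{TT})x_J^*$, which is \eqref{two}. The last claim follows from the Neumann series.
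\end{proof}

\head{Elimination in random order.} Remove the indices one at a time, in a uniformly random order independent of $I$. At \emph{level} $L$ there remains a set $T_L$ of $L$ indices, a proportion $p_L$ of them of type $+$. Let $\mf_L$ be generated by the sequence of removed indices and their types. When the level is clear, we write $B$ and $S$ for $B(T_L)$ and $S(T_L)$, and a prime refers to the next level. Given $\mf_L$, the next index $a$ is uniform in $T_L$, and independently its type is $+$ with probability $p_L$. One step of Gaussian elimination gives
\begin{equation}\label{step}
B'_{xy}=B_{xy}+t\,B_{xa}B_{ay},\qquad t=\frac{\tau_a}{1-\tau_aB_{aa}}\qquad(x,y\ne a).
\end{equation}

We follow four quantities. The first three are
\[
b_L=\max_{x,y}|B_{xy}|,\qquad \delta_L=\Bigl(\sum_x|B_{xx}|^2\Bigr)^{1/2},\qquad
Q_L=\max_x\max\Bigl\{\sum_y|B_{xy}|^4,\sum_y|B_{yx}|^4\Bigr\}.
\]
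For the fourth, let $K$ be one of the \emph{kernels} $B\circ\bar B$, $B\circ B$, $B\circ B^\top$ and, if $\beta=2$, $B\circ B^*$. For the first kernel put
\[
P=1-\Pi,\qquad \ml=\frac{1-S\circ\bar S}{|\kappa|^2}=1-K-\operatorname{diag}\bigl(2\re(\bar sB_{xx}/\bar\kappa)\bigr).
\]
For the others put $P=1$ and $\ml=1-K$. In every case $\|\ml\|\le C$ and, as $S$ is unitary, $\ml=P\ml P$. Let $W=PWP$ be the inverse of $\ml$ on the range of $P$, and let $Z=W-P$. Let $z_L$ be the maximum of $\|Z\|$ over the kernels, or $\infty$ if an inverse does not exist. By hypothesis $z_n$ is bounded.

Fix $0<\ep\le1/100$ and a large constant $\Lambda$, and put $\zeta_L=(L/n)^{1/2}+L^{-1/5}$. Call level $L$ \emph{regular} if
\[
|p_L-p|\le\frac{\log L}{\sqrt L},\quad b_L\le L^{-1/2+\ep},\quad \delta_L\le L^{\ep/2},\quad Q_L\le L^{-1+\ep/2},\quad z_L\le\Lambda\zeta_L .
\]
At a regular level with $L$ large, $t$ is bounded. Writing $\ee_a$ for expectation given $\mf_L$ and $a$, and $\mu_a=\ee_at$, we then have
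\begin{equation}\label{t}
|\mu_a|\le C(|B_{aa}|+|p_L-p|),\qquad \ee_at^2,\ \ee_a|t|^2=1+O(L^{-1/2+\ep}).
\end{equation}
Since $\ml Z=P-\ml$, we also have
\begin{equation}\label{ker}
\|B\circ\bar B-\Pi\|\le C\zeta_L,\qquad \|K\|\le C\zeta_L\ \text{ for the other kernels.}
\end{equation}

\begin{lem}\label{reg}
Let $\mr_L$ be the event that all levels from $n$ down to $L$ are regular. Then $\pp(\mr_L)=1-O(L^{-\infty})$, uniformly in $n\ge n_0(\ep)$.
\end{lem}

\begin{proof}
The condition on $p_L$ follows from Hoeffding's inequality. We claim that outside an event of probability $O(L^{-\infty})$, the following hold for all $L/2\le l<L$ such that the levels $L,\dots,l+1$ are regular:
\begin{align}
z_l&\le (l/L)^{1/2}z_L+L^{-1/5},\label{e1}\\
Q_l&\le Q_L+C/L+C\zeta_LL^{-1}\textstyle\sum_{l<j\le L}Q_j,\label{e2}\\
\delta_l&\le(l/L)^{1/2}\delta_L+L^{\ep/3}+C\zeta_LL^{-1}\textstyle\sum_{l<j\le L}\delta_j,\label{e3}\\
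b_l&\le b_L+CL^{-1/2+3\ep/4}.\label{e4}
\end{align}
In proving this we condition on $\mf_L$, stop at the first level that is not regular, and freeze a quantity attached to an index when that index is removed. We examine the step from a regular level $j\in[L/2,L]$. Each union bound involves at most $CL^2$ events.

{\it Proof of \eqref{e1}.} Write $K=B^1\circ B^2$. Each factor obeys \eqref{step}, with coefficients $t_1,t_2\in\{t,\bar t\}$. Hence
\[
K'_{xy}=K_{xy}+t_1B^1_{xa}B^2_{xy}B^1_{ay}+t_2B^2_{xa}B^1_{xy}B^2_{ay}+t_1t_2K_{xa}K_{ay}.
\]
Each of the two middle terms is a matrix of bounded norm multiplied on both sides by diagonal matrices of norm at most $b_j$. The last term has norm $O(L^{-1+4\ep})$. For the first kernel, the extra diagonal term in $\ml$ changes by $O(b_j^2)$, linearly in $t,\bar t$. Let $\hat\ml_{xy}=\ml_{xy}-K_{xa}K_{ay}/\ml_{aa}$ be the Schur complement of $\ml$. As $\ml_{aa}=1+O(b_j)$, \eqref{t} shows that $\ml'=\hat\ml-R$, where
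\[
\|R\|\le CL^{-1+4\ep},\qquad\|\ee_aR\|\le CL^{-3/2+5\ep}.
\]
Schur complements preserve zero row and column sums, so $\hat\ml=P'\hat\ml P'$. If $\ml f$ vanishes at $a$, then $\hat\ml$ maps the restriction of $f$ to that of $\ml f$. So the inverse of $\hat\ml$ on the range of $P'$ is the compression $\hat W$ of $W$ to that subspace, and
\[
W'=\hat W+\hat WR\hat W+O(\|R\|^2).
\]
Condition on the whole order, compress these identities to the range of $P$ at level $l$, and add them. By Theorem \ref{freed}, the matrix $Z$ at level $l$ is within $CL^{-1/2+5\ep}$ of a compression of $Z_{T_lT_l}$, the latter $Z$ being taken at level $L$.

At level $L$, the columns $Z_a$ of $Z=W(P-\ml)$ have length $O(L^{-1/2+2\ep})$, and $T_l$ is a uniform subset of $T_L$. So $\sum_{a\in T_l}Z_aZ_a^*$ is within $L^{-1/2+5\ep}$ of $(l/L)ZZ^*$. Thus $\|Z_{T_lT_l}\|\le(l/L)^{1/2}\|Z\|+L^{-1/4+3\ep}$, which proves \eqref{e1}.

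{\it Proof of \eqref{e2}.} The increment of $\sum_y|B_{xy}|^4$ is at most
\begin{align*}
&4\re\bigl(tB_{xa}(Bv)_a\bigr)+4|t|^2|B_{xa}|^2\sum_y|B_{ay}|^2|B_{xy}|^2\\
&\qquad+2\re\Bigl(t^2B_{xa}^2\sum_yB_{ay}^2\bar B_{xy}^2\Bigr)+CL^{-5/2+7\ep},
\end{align*}
where $v_y=\bar B_{xy}|B_{xy}|^2$. Since $|Bv|\le CL^{-1+3\ep}$, the first term is $O(L^{-3/2+4\ep})$, with mean square $O(L^{-4+8\ep})$ and mean $O(L^{-5/2+5\ep})$. The next two terms are $O(L^{-2+6\ep})$. Up to $O(L^{-5/2+7\ep})$, their means are $j^{-1}$ times quadratic forms in $B\circ\bar B$ and $B\circ B$, evaluated at vectors of squared length at most $Q_j$ and of bounded $\ell^1$ norm. By \eqref{ker}, these means are at most $CL^{-2}+C\zeta_LQ_j/L$. Theorem \ref{freed} with $u=CL^{-3/2+6\ep}$ controls the martingale part. Columns are treated in the same way.

{\it Proof of \eqref{e3}.} On the remaining indices, the increment of the vector $(B_{xx})$ is $t$ times column $a$ of $K=B\circ B^\top$. Its length is at most $CQ_j^{1/2}$, so the martingale part is $O(L^{\ep/4}\log^2L)$. Its mean is $j^{-1}(K-\operatorname{diag}K)\mu$, of length at most $C\zeta_L(\delta_j+\log L)/L$. Finally, the entries at level $L$ satisfy $\sum_{x\in T_l}|B_{xx}|^2\le(l/L)\delta_L^2+1$, by the bound for sampling without replacement.

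{\it Proof of \eqref{e4}.} The increment of $B_{xy}$ is $O(L^{-1+2\ep})$. Its mean square is at most $CQ_j/L\le CL^{-2+\ep/2}$. Its mean is at most $j^{-1}Q_j^{1/2}|\mu|\le CL^{-3/2+3\ep/4}$ in modulus. Now apply Theorem \ref{freed}.

To finish, discard the exceptional events of all levels above a given large one. Suppose that $l$ is the first of these levels that is not regular. Pass from $n$ to $l$ by repeated halving, with a shorter last step. Along this chain the $\zeta_L$ have a bounded sum. From \eqref{e1}, $z_l\le(z_n+C_0)\zeta_l$ with $C_0$ absolute, and this dictates the choice of $\Lambda$. Gronwall's inequality turns \eqref{e2} and \eqref{e3} into
\[
Q_l\le C(Q_n+1/l),\qquad \delta_l\le C\bigl((l/n)^{1/2}\delta_n+l^{\ep/3}\bigr),
\]
and \eqref{e4} gives $b_l\le b_n+Cl^{-1/2+3\ep/4}$. By (A), level $l$ is regular after all.
\end{proof}

The next two lemmas describe how typical entries, and then vectors, evolve under the elimination. Let $\gamma_q$ be the $q$th standard Gaussian moment.

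\begin{lem}\label{clt}
Let $J$ be the last four indices, labelled by their order, and condition on their types. Let $\xi_L=\re\sum c_{xy}B(T_L)_{xy}$, where the sum is over pairs of distinct elements of $J$, ordered if $\beta=2$ and unordered if $\beta=1$. Suppose that the coefficients depend only on the labels and that $\sum|c_{xy}|^2=2$. Then for fixed $q$ and $4\le L\le\sqrt n$,
\[
\ee\,\xi_L^q=\gamma_qL^{-q/2}+O(L^{-q/2-1/6}+n^{-1/5}).
\]
\end{lem}

\begin{proof}
Take $\ep$ small depending on $q$. The conditioning event has probability bounded below and $\xi_j$ is bounded. So in the step from level $j\le\sqrt n$ we may assume that this level is regular, at a cost $O(j^{-\infty})$. Given $\mf_j$, the tuple $J$ is uniform in $T_j$. Given also $J$, the index $a$ is uniform in $T_j\setminus J$, and the probability of type $+$ is $p_j+O(1/j)$, whatever $J$ and $a$ are.

The increment of $\xi$ is $O(j^{-1+2\ep})$. Up to $O(j^{-2})$, its mean given $\mf_j$ and $J$ is a combination of the entries $j^{-1}(B\operatorname{diag}(\mu)B)_{xy}$. The matrix in parentheses has Hilbert--Schmidt norm $O(j^\ep)$. So this mean is $O(j^{-2+\ep})$ in root mean square over $J$.

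Up to $O(j^{-5/2+5\ep})$, the conditional second moment of the increment is
\[
\frac1j\sum_{a\in T_j}\Bigl(\re\sum c_{xy}B_{xa}B_{ay}\Bigr)^2 .
\]
Expand the square. In a term with $\{x,y\}\ne\{x',y'\}$, some index of $J$ occurs only once. The sum over $a$ is then a coordinate of the image, under a matrix of bounded norm, of a vector of length $O(j^{-1+3\ep})$ that does not depend on that index. So it has root mean square $O(j^{-3/2+3\ep})$. In a term with $\{x,y\}=\{x',y'\}$, the sum over $a$ is $(K^2)_{xy}$ for a kernel $K$, or its conjugate. Kernels have Hilbert--Schmidt norm at most $j^{2\ep}$, and $\zeta_j\le2j^{-1/5}$. By \eqref{ker}, $(K^2)_{xy}$ therefore equals $1/j$ for the first kernel and $0$ for the others, with root mean square error $O(j^{-6/5+2\ep})$. So the second moment is $j^{-2}$, with root mean square error $O(j^{-11/5+2\ep})$.

Since $|\xi_j|\le Cj^{-1/2+\ep}$, the binomial theorem gives
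\[
\ee\,\xi_{j-1}^q-\ee\,\xi_j^q=\binom q2j^{-2}\,\ee\,\xi_j^{q-2}+O(j^{-q/2-7/6}).
\]
Sum from $j=\lfloor\sqrt n\rfloor$, where $\ee\,\xi_j^q=O(n^{-1/5})$ for $q\ge1$, and use induction on $q$ together with $\gamma_q=(q-1)\gamma_{q-2}$.
\end{proof}

From now on $\mr_m$ refers to $\ep=1/100$. For $m\le L$, let $Y_m=X(T_m)_{T_L\cdot}$. By \eqref{state}, $X(T_m)=X(T_L)Y_m$.

\begin{lem}\label{iso}
Let $m$ exceed a suitable constant. For every integer $q\ge1$ and every $\mf_L$-measurable row vector $v\in\cc^{T_L}$,
\[
\ee\bigl(|vY_m|^{2q}1_{\mr_m}\mid\mf_L\bigr)\le C_qL^{1/20}|v|^{2q}.
\]
\end{lem}

\begin{proof}
We may assume $q\ge2$. At a regular level $j$, write $v$ for $vY_j$. A vector $\psi$ in the range of $X(T_{j-1})$ satisfies $\psi_a=t\sum_{x\in T_{j-1}}B_{ax}\psi_x$. Hence $v'_x=v_x+tv_aB_{ax}$, and
\[
\Delta:=|v'|^2-|v|^2=|v_a|^2\Bigl(|t|^2\sum_{x\ne a}|B_{ax}|^2-1\Bigr)+2\re(tv_aw_a),
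\]
where $w_a=\sum_{x\ne a}B_{ax}\bar v_x$. We have $|w|\le C|v|$, and $\sum_{x\ne a}|B_{ax}|^2=1+O(b_j)$ by unitarity. So $|\Delta|\le C|v|^2$, and given $\mf_j$, \eqref{t} yields $\ee\Delta\le Cj^{-5/4}|v|^2$ and $\ee\Delta^2\le Cj^{-1}\|v\|_\infty^2|v|^2$. By Taylor's formula and Young's inequality, there is a constant $\lambda=\lambda(q)$ such that
\[
\ee|v'|^{2q}\le\Bigl(1+\frac1{20j}+Cj^{-5/4}\Bigr)|v|^{2q}+\frac\lambda j\sum_x|v_x|^{2q}.
\]
Next, the increment of $v_x$ is $O(j^{-1/2+\ep}|v_a|)$, and its mean given $a$ is $O(j^{-1+2\ep}|v_a|)$. Expand $|v_x'|^{2q}$ to first order, and use $\ee|v_a|^2=|v|^2/j$ and the fact that coordinate $a$ disappears. This gives
\[
\ee\sum_{x\ne a}|v'_x|^{2q}\le\Bigl(1-\frac1j\Bigr)\sum_x|v_x|^{2q}+Cj^{-5/4}|v|^{2q}.
\]
So in each regular step the mean of $|v|^{2q}+\lambda\sum|v_x|^{2q}$ grows at most by the factor $1+1/(20j)+Cj^{-5/4}$. Multiply these factors.
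\end{proof}

\head{Two replicas.} The estimates so far have errors that are small only at high levels. The next lemma has no error in the limit, although the level is fixed.

\begin{lem}\label{gauss}
Fix a large $m$. There is an invertible $m\times m$ matrix $R$, determined by $I$ and the order, with the following property. The vectors $x_i(T_m)R$, $i\notin T_m$, lie in $\ff^m$. On the event $\mr_m$, their empirical distribution over the indices of either type converges in probability, as $n\to\infty$, to the standard Gaussian law on $\ff^m$.
\end{lem}

\begin{proof}
Let $L=\lceil\log n\rceil$, $x_i=x_i(T_L)$ and $Y=Y_m$, so that $x_i(T_m)=x_iY$. For $i\notin T_L$ put $\hat x_i=x_i1_{\{|x_i|\le2\}}$. These vectors are $\mf_L$-measurable. By \eqref{two} and Lemma \ref{reg}, the expected proportion of indices affected by the truncation tends to zero.

Call a unit vector $(u_1,u_2)\in\ff^2$ together with two types a \emph{recipe}. Given a recipe, draw $i_1,i_2$ independently and uniformly among the indices of those types outside $T_L$, and let $\eta=u_1\hat x_{i_1}+u_2\hat x_{i_2}$. Fix $q\ge1$. Regard $\eta$ as a vector in $\rr^{2L}$, and let $\mathsf M=\ee(\eta^{\otimes q}\mid\mf_L)$.

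{\it Step 1: all recipes give nearly the same tensor.} For two recipes, $\ee\langle\mathsf M,\mathsf M'\rangle=\ee(\re\eta\eta'^*)^q$, where $\eta$ and $\eta'$ are drawn independently. Let $J$ be the four indices involved. Up to $O(L/n)$ in total variation, $(I,T_L\cup J,J)$ has the law of $(I,T_{L+4},T_4)$ conditioned on the types in $T_4$. By Lemmas \ref{alg}(c) and \ref{reg}, for any $\ep>0$ and with probability $1-O(L^{-\infty})$, there is no truncation and
\[
x_ix_j^*=|\kappa|^{-1}\bigl(e_{ij}B_{ij}+\overline{e_{ij}B_{ji}}\bigr)+O(L^{-1+2\ep})\qquad(i\ne j\in J).
\]
Here $B=B(T_L\cup J)$, and $e_{ij}$ is a unimodular number determined by the types. So to this accuracy $\re\eta\eta'^*$ is $(2/\beta)^{1/2}|\kappa|^{-1}$ times a variable $\xi_{L+4}$ as in Lemma \ref{clt}. Consequently
\[
\ee\langle\mathsf M,\mathsf M'\rangle=\gamma_q\Bigl(\frac{2}{\beta|\kappa|^2L}\Bigr)^{q/2}+O(L^{-q/2-1/6}).
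\]
The main term does not depend on the recipes. Hence
\begin{equation}\label{mmd}
\ee|\mathsf M-\mathsf M'|^2\le CL^{-q/2-1/6}.
\end{equation}

{\it Step 2: the difference is invisible at level $m$.} Given $I$ and the order, a mixed moment of degree $q$ of the real coordinates of $\eta Y$ has the form $\langle\mathsf M,y_1\otimes\dots\otimes y_q\rangle$. Here each $y_r$ is the adjoint of a column of $Y$ or of $-iY$. Put $\mathsf y=1_{\mr_m}\,y_1\otimes\dots\otimes y_q$. Given $\mf_L$, run the rest of the elimination a second time, with an independent order and independent types. Mark the resulting objects with a tilde. By the Cauchy--Schwarz inequality,
\begin{align*}
\ee\bigl(\langle\mathsf M-\mathsf M',\mathsf y\rangle^2\mid\mf_L\bigr)
&\le|\mathsf M-\mathsf M'|^2\,\bigl|\ee(\mathsf y\otimes\mathsf y\mid\mf_L)\bigr|\\
&=|\mathsf M-\mathsf M'|^2\,\ee\bigl(\langle\mathsf y,\tilde{\mathsf y}\rangle^2\mid\mf_L\bigr)^{1/2}.
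\end{align*}
Apply Lemma \ref{iso} first to the $m$ rows of $\tilde Y^*$, and then to the $L$ coordinate vectors. Given $\mf_L$, this yields
\[
\ee\langle\mathsf y,\tilde{\mathsf y}\rangle^2\le\ee\bigl(\|\tilde Y^*Y\|^{2q}1_{\mr_m}1_{\tilde\mr_m}\bigr)
\le CL^{1/20}\,\ee\bigl(\|\tilde Y\|_{\mathrm{HS}}^{2q}1_{\tilde\mr_m}\bigr)\le CL^{q+1/10}.
\]
With \eqref{mmd} we get $\ee\langle\mathsf M-\mathsf M',\mathsf y\rangle^2\le CL^{1/20-1/6}\to0$. So on $\mr_m$, any given conditional moment of $\eta Y$ is the same for any two recipes, up to $o(1)$ in probability.

{\it Step 3: nondegeneracy.} Let $\Sigma$ be the average of $Y^*\hat x_i^*\hat x_iY$ over the indices of type $+$ outside $T_L$. Let $\sigma$ be its least eigenvalue, and $w$ a corresponding unit eigenvector. Draw a new uniform set $J$ of $r$ indices outside $T=T_m$, and let $S=S(T\cup J)$. By Lemma \ref{reg}, with probability $1-O(1/r)$ we have $\|S_{TT}\|\le|s|+mr^{-1/4}$. For large $r$, unitarity then bounds $|S_{JT}w|$ below by a positive constant. The vector $\psi=X(T)w$ satisfies $(\Theta_J-S_{JJ})\psi_J=S_{JT}w$, so $\sum_{i\in J}|x_iYw|^2$ is bounded below as well.

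With probability $1-o(1)$, the set $J$ avoids $T_L$ and the truncated indices. By Step 2, on $\mr_m$ the conditional mean of $\sum_{i\in J\setminus T_L}|\hat x_iYw|^2$ is at most $r\sigma+o(1)$ in probability. Markov's inequality gives
\[
\limsup_{n\to\infty}\pp(\mr_m,\ \sigma\le r^{-2})\le C/r .
\]
Thus $\|\Sigma^{-1}\|$ is bounded in probability on $\mr_m$.

{\it Step 4: the limit.} If $\beta=1$, then $\me$ is symmetric, so by \eqref{two} the vectors $x_i(T_m)$, $i\notin T_m$, have real inner products. After a unitary change of coordinates we may take them to be real. Let $R=\Sigma^{-1/2}$ in these coordinates, or $R=1$ if $\Sigma$ is singular.

By Step 3, the conclusion of Step 2 holds also for $\eta YR$. Let $\chi,\chi'$ be independent samples of $\hat x_iYR$ of type $+$. Comparing $\chi$ with $-\chi$, and with $i\chi$ if $\beta=2$, we find that its moments of degree one and two converge to the standard Gaussian ones. A moment of degree $q\ge3$ of $(\chi+\chi')/\sqrt2$ is $2^{1-q/2}$ times the same moment of $\chi$, plus a polynomial in lower moments. By induction, all moments of $\chi$ converge to the Gaussian ones. By Step 2, so do those for type $-$. The method of moments completes the proof.
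\end{proof}

\head{Symmetry.} Gaussian vectors are rotation invariant. Since $S(J)$ does not know how the types are arranged inside $J$, it inherits this invariance in several different ways. Together they determine its law.

\begin{lem}\label{cauchy}
Fix $r$ and a sequence of $r$ types. Given $I$, let $J$ be a uniform $r$-tuple of distinct indices with these types. Then $H_{JJ}$ converges in law to the Cauchy ensemble of order $r$.
\end{lem}

\begin{proof}
We first note a fact about weak convergence. Suppose that random vectors $\Xi_n$ converge in law to a vector $\Xi$ that has a density. Let $F_n=P_n/Q_n$ be uniformly bounded rational functions of bounded degree, with $Q_n$ nowhere zero. Then $\ee F_n(\Xi_n)-\ee F_n(\Xi)\to0$. Indeed, normalize the coefficient vector of $Q_n$ to have length one. Along a subsequence $Q_n\to Q\ne0$ and $P_n\to P$. So $F_n\to P/Q$ locally uniformly outside the closed null set $\{Q=0\}$, and both expectations converge to $\ee(P/Q)(\Xi)$.

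Extend the given sequence of types to one of length $\ell\ge3$ that contains both types, and let $J$ now be the corresponding $\ell$-tuple, drawn independently of the order. Let $f$ be a polynomial in the entries of a matrix and their conjugates. Then $H\mapsto f(V(H))$ is bounded and Lipschitz on Hermitian matrices. By \eqref{two} and Lemma \ref{reg}, with probability $1-O(1/m)-o(1)$ the event $\mr_m$ occurs and
\[
\|H_{JJ}-\Xi_nN_0\Xi_n^*\|\le Cm^{-1/4},\qquad \Xi_n=x_J(T_m)R,\quad N_0=R^{-1}N_{T_mT_m}(R^{-1})^* .
\]
Condition on $I$ and the order, which fixes $N_0$. By Lemma \ref{gauss}, $\Xi_n$ is asymptotically a standard Gaussian matrix over $\ff$, whose law is invariant under left multiplication by any unitary matrix $O$ over $\ff$. Apply the fact above to $\Xi\mapsto f(V(\Xi N_0\Xi^*))$. Letting $n\to\infty$ and then $m\to\infty$, we get
\[
\ee f(V(H_{JJ}))-\ee f(OV(H_{JJ})O^*)\to0 .
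\]

The law of $S(J)$ does not change when the prescribed types are permuted, because the law of $(J,I\setminus J)$ does not. Pass to a subsequence along which $w_\pm$ converge and $\phi(S(J))$ converges in law to a matrix $\Phi$. The limit $\zeta$ of $w_+/w_-$ is not real, since $\phi(\theta_+)$ and $\phi(\theta_-)$ stay apart. The pairs $(W_1,W_2)$ of unitary matrices for which $W_1\Phi W_2^{-1}$ has the law of $\Phi$ form a closed group. By Lemma \ref{alg}(a), it contains $(\Omega O\Omega^{-1},\Omega^{-1}O\Omega)$, where $\Omega$ is the limit of $\Omega_J$ for any permutation of the types.

Fix $i\ne j$, and let $e(z)$ be the matrix with entries $z$ at $(i,j)$, $-\bar z$ at $(j,i)$, and $0$ elsewhere. We can give $i$ and $j$ equal types or different ones. So the Lie algebra of the group contains
\[
(e(z),e(z))\quad\text{and}\quad(e(\zeta z),e(\bar\zeta z))\qquad\text{for all } z\in\ff .
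\]
If $\beta=2$, the real span of these elements contains $(e(z),0)$ for all $z\in\cc$. If $\beta=1$, it contains $(e(z),e(\bar z))$ for all $z\in\cc$. As $i$ and $j$ vary, the $e(z)$ generate the Lie algebra of $SU(\ell)$. Hence the law of $\Phi$ is invariant under the action of $SU(\ell)$ defined before Lemma \ref{det}. Since $\Omega$ normalizes $SU(\ell)$, so is the limiting law of $V(H_{JJ})$.

That law is therefore a mixture of the measures $\nu_{\ell,u}$. In particular $H_{JJ}$ converges in law along the subsequence. Its $r\times r$ corner is the matrix in the statement, whose law does not depend on $\ell$. Let $\ell\to\infty$ and apply Lemma \ref{det}.
\end{proof}

We also need to know that $H$ has no large entries that random sampling would miss.

\begin{lem}\label{tight}
For every $q\ge1$, the averages $n^{-2}\sum_{i,j}|H_{ij}|^q$ and $n^{-1}\sum_i|H_{ii}|^q$ are bounded in probability.
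\end{lem}

\begin{proof}
Let $J$ be a uniform pair, $T$ a uniform set of size $L$ disjoint from it, and $d=6q+10$. Note that $\|N_{TT}\|\le C(1+\|H_{TT}\|)$. By \eqref{two}, Lemma \ref{reg} and Markov's inequality, with probability $1-O(1/L_0)$ the set $I$ satisfies
\[
\pp\bigl(\|H_{JJ}\|>C(1+\|H_{TT}\|)\mid I\bigr)\le L^{-d}\qquad\text{for all } L_0\le L\le n/8 .
\]
Fix such an $I$. Let $h(L)$ be the least median of $1+\|H_{TT}\|$ over all sets $T$ of size $L$. For each $J$, at least a quarter of the sets disjoint from $J$ give a value at most $h(L)$. So
\[
\pp\bigl(\|H_{JJ}\|>Ch(L)\mid I\bigr)\le4L^{-d}.
\]
A union bound over pairs now gives $h(L^2)\le1+CL^2h(L)$ when $L^2\le n$. Let $L_{j+1}=L_j^2$, with $L_0$ large. By induction $h(L_j)\le h(L_0)L_j^3$, and so
\[
\pp\bigl(\|H_{JJ}\|>Ch(L_0)L_j^3\mid I\bigr)\le4L_j^{-d}\qquad\text{whenever } L_j\le n/8 .
\]
For the last such $j$ the right side is less than $n^{-2}$, so the left side is zero. Summing over $j$, we get $\ee(\|H_{JJ}\|^q\mid I)\le C(L_0)\,h(L_0)^q$. Finally, $h(L_0)$ is bounded in probability by Lemma \ref{cauchy}.
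\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $I$, let $J=(i_1,\dots,i_r)$ consist of independent uniform elements of $I$. Expand $\tr(H_{JJ}/r)^q$, $q\ge2$, as a sum over $q$-tuples of labels in $\{1,\dots,r\}$. For distinct labels, the product of entries has conditional mean $\tr(H_{II}/k)^q$. Products with disjoint labels are conditionally independent. Only a proportion $O(1/r)$ of the tuples have a repeated label, and only a proportion $O(1/r)$ of the pairs of tuples meet. By H\"older's inequality and Lemma \ref{tight},
\[
\tr(H_{JJ}/r)^q-\tr(H_{II}/k)^q\to0
\]
in probability as $n\to\infty$ and then $r\to\infty$, and both traces are bounded in probability.

Let $f$ be continuous with compact support, and put $h(y)=f(-1/(\pi y))$, $h(0)=0$. Then $h$ is continuous and vanishes near $0$. Approximating $h(y)/y^2$ by polynomials, uniformly on a large interval, we get
\[
\tr h(H_{JJ}/r)-\tr h(H_{II}/k)\to0
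\]
in the same sense. For fixed $r$, the indices in $J$ are distinct with probability $1-o(1)$. So by Lemma \ref{cauchy} the first trace converges in law to
\[
\sum_{j=1}^r f\Bigl(-\frac r\pi\tan\frac{\varphi_j}2\Bigr),
\]
where the $\varphi_j$ are the eigenangles of the circular ensemble. That ensemble is invariant under $\varphi\mapsto-\varphi$, so as $r\to\infty$ this sum converges in law to the sum of $f$ over $\sine_\beta$.

By Lemma \ref{alg}(b), the second trace is $\sum_if\bigl(y_i/(1-\pi h_0y_i/k)\bigr)$, where $y_i=k\rho(\lambda_i-E)$. Hence the points $y_i/(1-\pi h_0y_i/k)$ converge in law to $\sine_\beta$. The M\"obius map applied here tends to the identity of $\rr\cup\{\infty\}$, so the $y_i$ have the same limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{had}]
The first claim follows from the first illustration, with $\alpha=O(n^{-1/2})$. Since $E$ may depend on $n$ in Theorem \ref{main}, the convergence is uniform over $E\in[a,b]$.

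Let $\nu$ be the Gaudin--Mehta distribution and let $0\le f\le1$ be uniformly continuous. Cut $[a,b]$ into consecutive intervals $[E,E+r/(k\rho(E)))$ and a remainder. For each of these intervals, sum $f$ over the normalized gaps inside it. By the ergodic theorem for $\sine_1$, if $r$ and then $n$ are large, this sum divided by $r$ is close to $\int f\,d\nu$ with probability close to one. Discarding the intervals where this fails, we find that in probability
\begin{equation}\label{low}
\frac1k\sum_{\lambda_i\in[a,b]}f\bigl(k\rho(\lambda_i)(\lambda_{i+1}-\lambda_i)\bigr)\ge\int f\,d\nu\int_a^b\rho-o(1).
\end{equation}
Both eigenspaces of $M$ have dimension $n/2+o(n)$. So each of $\pm1$ is an eigenvalue of $A$ with multiplicity at least $k-n/2-o(n)$, and the proportion of the $\lambda_i$ in $(-1,1)$ is at most $\min\{p,1-p\}/p+o(1)$. But $\min\{p,1-p\}/p$ is the total mass of $\rho$. As \eqref{low} holds for every interval, it must be an asymptotic equality for $f=1$. Applying it to $f$ and to $1-f$ then gives equality for every $f$.
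\end{proof}

\end{document}
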